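\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\ii}{\sqrt{-1}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
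\newtheorem{example}{Example}

\begin{document}

\title[Dirac operators for singular metrics]
{Fredholm and self-adjoint Dirac operators for singular metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition on a singular conformal factor for the Dirac
operator to be Fredholm. We determine when all metrics of class $C^\alpha \cap W^{1,p}$ have
essentially self-adjoint Dirac operators, and in which dimensions a self-adjoint extension
always exists.
\end{abstract}


\maketitle

\section{Introduction} \label{sect1}

To do index theory with a Dirac operator, one needs it to be self-adjoint and Fredholm.
For a smooth metric on a closed manifold, both properties are automatic. For a singular metric
either one can fail. Lott \cite{Lott} gave sufficient conditions for the Fredholm property on
surfaces, and raised the questions of existence and uniqueness of self-adjoint extensions in higher
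dimension. In this paper we find the exact condition for the Fredholm property within a
smooth conformal class, in all dimensions, and give sharp answers to the two questions.

Let $M$ be a closed spin manifold of dimension $n \ge 2$, with spinor bundle $SM$.
Let $g_0$ be a smooth metric, with Dirac operator $D_0$. We first consider metrics
$g = e^{2\sigma} g_0$, where $\sigma : M \to \R$ is measurable. Put
$\mu = e^\sigma \dvol_{g_0}$ and $\cH = L^2(SM, \mu)$.
Multiplication by $e^{(n-1)\sigma/2}$ is an isometry from $L^2(SM, \dvol_g)$ to $\cH$, which
formally takes the Dirac operator of $g$ to $e^{-\sigma} D_0$. We assume that
$e^\sigma \in L^1$, which just says that smooth spinors belong to $\cH$. (When no measure is
indicated, it is $\dvol_{g_0}$.) Define
\begin{equation} \label{1.1}
\hD = e^{-\sigma} D_0, \qquad
\Dom(\hD) = \{ u \in \cH \cap L^1 \: : \: D_0 u \in e^\sigma \cH \text{ as a distribution} \}.
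\end{equation}
If $e^{-\sigma} \in L^1$ then $\cH \subset L^1$, and $\hD$ is the maximal extension of the operator
on smooth spinors.

Suppose that $n=2$, that $g$ has finite area and that $e^{-\sigma} \in L^1$. Lott
\cite[Theorem 3]{Lott} showed that the chiral halves $\hD_\pm$ are then Fredholm of index zero,
with the same kernels $\HH^0(M, K^{\frac12})$ and $\HH^1(M, K^{\frac12})$ as in the smooth case.
It turns out that the Fredholm property is governed by the way in which $\mu$ concentrates in
codimension one. Given a finite measure $\nu$ on $\R^n$, put
\[
\theta_\nu(x,r) = \frac{\nu(B(x,r))}{r^{n-1}}, \qquad
\beta_\nu(x,r)^2 = \inf_L \frac{1}{r^{n+1}} \int_{B(x,r)} \dist(y,L)^2 \, d\nu(y),
\]
where $L$ runs over affine hyperplanes. Let $[\nu] \in [0,\infty]$ be the least $C$ such that
for every ball $B(z,s)$,
\begin{equation} \label{1.2}
\theta_\nu(z,s) \le C \quad \text{and} \quad
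\int_{B(z,s)} \int_0^s \beta_\nu(x,r)^2 \, \theta_\nu(x,r) \, \frac{dr}{r} \, d\nu(x)
\le C^2 \, \nu(B(z,s)).
\end{equation}

\begin{theorem} \label{thm1}
Suppose that $e^\sigma \in L^1$. Then $\hD$ is Fredholm if and only if each point of $M$ is the
center of a coordinate ball $U$ with $[\mu|_U] < \infty$. In this case:
\begin{enumerate}
\item $\hD$ is self-adjoint and $\Ker(\hD) = \Ker(D_0)$. If $n$ is even then $\hD_+$ has index
$\widehat{A}(M)$.
\item If $e^{-\sigma} \in L^1$ then $C^\infty(SM)$ is a core for $\hD$, so the minimal and maximal
extensions coincide.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{thm2}
Suppose that $e^\sigma \in L^1$. Then $\hD$ is self-adjoint with compact resolvent if and only if
$\lim_{r \to 0} [\mu|_{B(x,r)}] = 0$ in coordinates around each $x \in M$. This holds whenever $g$ has finite volume.
When it holds, the number $N_\pm(\lambda)$ of eigenvalues of $\pm \hD$ in $(0,\lambda)$ satisfies
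\begin{equation} \label{1.3}
\lim_{\lambda \to \infty} \lambda^{-n} N_\pm(\lambda) = C_n \vol(M,g) \in (0, \infty], \qquad
C_n = 2^{\lfloor n/2 \rfloor - 1} (2\pi)^{-n} \vol(B^n).
\end{equation}
\end{theorem}

Thus in Lott's theorem the dimension can be arbitrary, the hypothesis on $e^{-\sigma}$ can be
dropped, and finite area can be replaced by a condition that is also necessary. The two
self-adjoint operators constructed in \cite[Section 7]{Lott} are always the same; this was shown there
for finitely many cone points of angle at most $2\pi$. There are metrics with
discrete spectrum for which $e^\sigma$ lies in no $L^p$ with $p > 1$. On the other hand,
the first inequality in (\ref{1.2}) is not enough for the Fredholm property.

The proof of Theorem \ref{thm1} reduces the question to the boundedness of the Riesz transform on $L^2(\mu)$.
The deep input is the characterization of this boundedness by (\ref{1.2}), due to Azzam, D\k{a}browski,
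Girela-Sarri\'on and Tolsa \cite{AT,DT,GS}. Dirac operators with bounded, possibly vanishing, conformal
factors were studied by Ammann \cite{Ammann}. The weighted Green's operator that we use also appears,
as a compact operator on surfaces, in work of Martynyuk \cite{Martynyuk}.

We next allow the conformal class to be singular. Suppose that $n \ge 3$ and that $g$ is biLipschitz
to $g_0$, with coefficients in $W^{1,2}$. Its Dirac operator $D$ is symmetric on
$C^\infty(SM) \subset L^2(SM, \dvol_g)$. Let $D_{min}$ be the closure and let $D_{max}$ be the adjoint.
As recalled in \cite[Remark 7]{Lott}, work of Bartnik and Chru\'sciel \cite{BC} gives
$D_{min} = D_{max}$ when $g \in W^{1,n}$. Cecchini, Hanke and Schick \cite{CHS} proved the index
theorem for $g \in W^{1,p}$ with $p > n$. Below the exponent $n$, LeFloch \cite{LeFloch} obtained
Dirac estimates in dimension three when, up to a conformal factor, $\nabla g$ is locally a small multiplier from
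$W^{1,2}$ to $L^2$. Gao \cite{Gao} characterized essential self-adjointness for bounded coframes with
bounded exterior derivative. The next result needs neither condition.

\begin{theorem} \label{thm3}
Suppose that $n \ge 3$, $2 \le p \le n$ and $0 \le \alpha < 1$.
\begin{enumerate}
\item If $\alpha \ge \frac{n-p}{2n-p}$ then for every metric $g \in C^\alpha \cap W^{1,p}$, the
operator $D$ is essentially self-adjoint. Its closure has compact resolvent and, if $n$ is even, its positive chiral half has
index $\widehat{A}(M)$.
\item If $\alpha < \frac{n-p}{2n-p}$ then $M$ has a metric $g \in C^\alpha \cap W^{1,p}$, smooth
outside of a countable closed set, for which $\Dom(D_{max})/\Dom(D_{min})$ is infinite dimensional.
Neither $D_{min}$ nor $D_{max}$ is self-adjoint or Fredholm.
\end{enumerate}
\end{theorem}

For example, for $W^{1,2}$-metrics in dimension three the threshold is $\alpha = \frac14$.
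We prove part (1) for a larger class, which contains discontinuous metrics; see Assumption \ref{ass1}.

Finally, Lott considers metrics of finite volume for which an orthonormal frame $e_i^{\: \mu}$ and
its connection coefficients $\omega_{ijk}$ are $L^2$ with respect to $\dvol_g$
\cite[Assumption 3]{Lott}. There is also a version for spinors coupled to quarter densities, in which $e_i^{\: \mu}$,
$\omega_{ijk}$ and $e_i^{\: \mu} \partial_\mu \log|g|$ are $L^2$ with respect to $|g|^{\frac14} dx$
\cite[Assumption 2]{Lott}. He shows that the symmetric Dirac operator on smooth sections has a
self-adjoint extension when $n$ is even, and leaves the odd case open.

\begin{theorem} \label{thm4}
In either of these two settings, the following holds. If $n \not\equiv 1 \pmod 4$ then the symmetric Dirac
operator always has a self-adjoint extension. If $n \equiv 1 \pmod 4$ and $n \ge 5$ then every closed spin
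$n$-manifold has a metric for which it has none.
\end{theorem}

The metrics in the last statement are not biLipschitz to smooth ones, and we do not know whether there are
biLipschitz $W^{1,2}$-examples.

Section \ref{sect2} has notation and the results that we need about singular integrals.
Theorem \ref{thm1} is proved in Section \ref{sect3}. Section \ref{sect4} contains the proof of Theorem
\ref{thm2}, along with examples. The two parts of Theorem \ref{thm3} are proved in Sections \ref{sect5}
and \ref{sect6}, and Theorem \ref{thm4} in Section \ref{sect7}.

\section{Background} \label{sect2}

In this section we write the Dirac operator in terms of a frame, and then recall some facts about Riesz transforms.
Repeated indices are summed.

\subsection{Frames} \label{subsect2.1}
We keep the Hermitian bundle $SM$ and its Clifford multiplication $c$ fixed, with
$c(v)^2 = -|v|_{g_0}^2$. A metric $g$ is described by an orientation preserving automorphism $B$ of $TM$ that takes
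$g_0$-orthonormal frames $\{e_i^0\}$ to $g$-orthonormal frames $\{e_i\}$; compare \cite{BG} and
\cite[Section 2]{Lott}. Unless otherwise stated, $B$ is symmetric and positive definite. Put
$c_i = c(e_i^0)$ and let $\{\tau^i\}$ be dual to $\{e_i\}$. In a spin frame over $\{e_i^0\}$, we have
$D = c_i e_i + \frac14 g(\nabla_{e_i} e_j, e_k) c_i c_j c_k$.
Put $w = (\dvol_g/\dvol_{g_0})^{\frac12}$ and $Q = w D w^{-1}$. Separating the terms in which $i,j,k$
are distinct gives
\begin{equation} \label{2.1}
Q = c_i \left( e_i + \frac12 \Div_{g_0} e_i \right) +
\frac18 \sum_{i,j,k \text{ distinct}} \tau^k([e_i,e_j]) \, c_i c_j c_k.
\end{equation}

Put $\cW = L^\infty \cap W^{1,2}$ and suppose that $B, B^{-1} \in \cW$. Then (\ref{2.1}) is a symmetric
operator on $\cW(SM) \subset L^2(SM)$, with bounded leading coefficients and a zeroth order term in $L^2$.
A uniformly bounded sequence that converges in $W^{1,2}$ converges in the graph norm of $Q$. Since
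$w^{\pm 1} \in \cW$, both $C^\infty(SM)$ and $w C^\infty(SM)$ are dense in $\cW(SM)$ for this norm.
We can therefore identify $D_{min}$ with the closure of $Q$ on either $C^\infty(SM)$ or $\cW(SM)$.
It also follows that $D_{min}$ is covariant under spin gauge transformations of class $\cW$.

\subsection{Singular integrals} \label{subsect2.2}
Let $\nu$ be a finite compactly supported measure on $\R^n$ with no atoms. Given a kernel $K(x,y)$, let $\|K\|_\nu^*$ be the
supremum over $\epsilon > 0$ of the $L^2(\nu)$-operator norms of
$f \mapsto \int_{|x-y| > \epsilon} K(x,y) f(y) \, d\nu(y)$. We regard a function of $z$ as a kernel by putting
$z = x-y$. Let $\cR(z) = z/|z|^n$ be the Riesz kernel. There is a constant $C = C(n)$ such that
\begin{equation} \label{2.2}
[\nu] \le C \|\cR\|^*_\nu \qquad \text{and} \qquad
\|K\|^*_\nu \le C \, \|K\|_{C^2(S^{n-1})} \, [\nu]
\end{equation}
for every smooth odd function $K$ on $\R^n - \{0\}$ that is homogeneous of degree $1-n$. The first
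inequality is due to D\k{a}browski and Tolsa \cite{DT}, following Azzam and Tolsa \cite{AT} for $n=2$.
The second is due to Girela-Sarri\'on \cite{GS}.

Now suppose that $\nu$ is absolutely continuous. If $|K(x,y)| \le C |x-y|^{1-n}$ and $f \in L^2(\nu)$ then
$\int K(x,y) f(y) \, d\nu(y)$ converges absolutely for almost all $x$. Let
$\|K\|_\nu \in [0,\infty]$ be the norm of this untruncated operator on $L^2(\nu)$. It is monotonic in $\nu$.
Let $\nu_N$ be the restriction of $\nu$ to the set where its density is at most $N$. Then
$\|K\|_{\nu_N}$ is finite. Dominated convergence and Fatou's lemma give
\begin{equation} \label{2.3}
\|K\|_\nu = \sup_N \|K\|_{\nu_N} \qquad \text{and} \qquad \|K\|_\nu \le \|K\|^*_\nu.
\end{equation}

\begin{lemma} \label{lem1}
If $\nu$ is absolutely continuous then $C^{-1} [\nu] \le \|\cR\|_\nu \le C [\nu]$. If in addition $\nu$ is
supported in a ball of radius $r$, and $|K(x,y)| \le |x-y|^{\frac32 - n}$, then
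$\|K\|_\nu \le C \sqrt{r} \, \|\cR\|_\nu$. Here $C = C(n)$.
\end{lemma}
\begin{proof}
We use Schur multipliers, as in \cite{LT}. If $m$ has an integrable Fourier transform then multiplying a
kernel by $m((x-y)/\epsilon)$ increases its norm by at most a factor of $C\|\widehat{m}\|_{L^1}$, as one sees by
conjugating with exponentials and integrating. Choose $\chi \in C^\infty_c(\R^n)$ with $0 \le \chi \le 1$ and
$\chi = 1$ on the unit ball. The functions $m_j(z) = z_j |z|^{n-2} \chi(z)$ have Fourier transforms that are
$O(|\xi|^{1-2n})$, and
\[
k_\epsilon(z) := \epsilon^{1-n} \chi(z/\epsilon) = m_j(z/\epsilon) \, \cR_j(z).
\]
Hence $k_\epsilon$ and $(1 - \chi(z/\epsilon)) \cR$ have norms at most $C \|\cR\|_\nu$. The latter
kernel differs from the truncated Riesz kernel by at most $k_\epsilon$, so
$\|\cR\|_\nu^* \le C \|\cR\|_\nu$. With (\ref{2.2}) and (\ref{2.3}), this proves the first statement.
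For the second, $|K|$ is bounded on the ball by $C \sum_{j \ge 0} \sqrt{\epsilon_j} \, k_{\epsilon_j}$, where
$\epsilon_j = 2^{1-j} r$.
\end{proof}

\section{The Fredholm property in a conformal class} \label{sect3}

In this section we prove Theorem \ref{thm1}. Proposition \ref{prop1} relates the Fredholm property to a
weighted Green's operator, and Proposition \ref{prop2} estimates the norm of this operator on small balls.
We assume that $e^\sigma \in L^1$.

Put $\cK = \Ker(D_0) \subset \cH$. Let $G$ be the Green's operator of $D_0$, which vanishes on $\cK$ and inverts
$D_0$ on the $L^2(\dvol_{g_0})$-complement. Its kernel $G(x,y)$ is smooth off the diagonal and is $O(d(x,y)^{1-n})$.
Hence
\[
G_\mu f = G(e^\sigma f) = \int_M G(\cdot,y) f(y) \, d\mu(y)
\]
defines a bounded map from $\cH$ to $L^1$. Let $\cK^\perp$ be the orthogonal complement of $\cK$ in $\cH$,
and let $\Pi$ be the orthogonal projection onto it.

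\begin{proposition} \label{prop1}
$\hD$ is Fredholm if and only if $G_\mu$ is a bounded operator on $\cH$. In this case, statements (1) and (2)
of Theorem \ref{thm1} hold, and the inverse of $\hD$ on $\cK^\perp$ is $\Pi G_\mu \Pi$.
\end{proposition}
\begin{proof}
By elliptic regularity, $\Ker(\hD) = \cK$. If $\hD u = f$ then pairing the equation $D_0 u = e^\sigma f$ with
elements of $\cK$ shows that $f \in \cK^\perp$. Applying $G$ shows that $u - G_\mu f \in \cK$. Conversely, if
$f \in \cK^\perp$ then $D_0 G_\mu f = e^\sigma f$.

Let $\cH_0$ be the dense subspace of elements $f \in \cH$ for which $e^\sigma f$ is bounded. For such $f$, the spinor
$G_\mu f$ is bounded and so lies in $\cH$. Suppose that the image of $\hD$ is closed and has finite codimension.
Its sum with $\cH_0$ is then all of $\cH$. As $G_\mu$ sends both subspaces into $\cH$, it sends $\cH$ into $\cH$.
Its graph is closed, by its continuity as a map to $L^1$. Hence it is bounded.

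Conversely, suppose that $G_\mu$ is bounded on $\cH$. It is symmetric on $\cH_0$, so
$S = \Pi G_\mu \Pi$ is a bounded self-adjoint operator on $\cK^\perp$. By the first paragraph,
$\Dom(\hD) = \cK \oplus S \cK^\perp$ and $\hD S f = f$ for $f \in \cK^\perp$. Thus $S$ is injective and
$\hD = 0 \oplus S^{-1}$. This is self-adjoint, with image $\cK^\perp$. If $n$ is even then the index of $\hD_+$ is
$\dim \cK_+ - \dim \cK_- = \widehat{A}(M)$.

Finally, suppose also that $e^{-\sigma} \in L^1$. Then $C^\infty(SM) \subset \Dom(\hD)$. An element of
$\cH \subset L^1$ that is orthogonal to $\hD C^\infty(SM)$ is a distributional solution of $D_0 u = 0$. Hence
$\hD C^\infty(SM)$ is dense in $\cK^\perp$. Since $S$ is bounded and $\cK \subset C^\infty(SM)$, it follows that
$C^\infty(SM)$ is a core.
\end{proof}

Given a measurable set $U \subset M$, let $\|G\|_U \in [0,\infty]$ be the norm of $1_U G_\mu 1_U$ on $\cH$.

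\begin{proposition} \label{prop2}
Fix a point $x_0 \in M$ and coordinates around it. There are $r_0 > 0$ and $C < \infty$, independent of $\sigma$,
such that if $U = B(x_0,r)$ and $r \le r_0$ then
\[
C^{-1} [\mu|_U] \le \|G\|_U \le C [\mu|_U].
\]
\end{proposition}
\begin{proof}
Choose a spin frame near $x_0$, and let $L(x)$ be the matrix of the underlying $g_0$-orthonormal coframe. As $G$ is a classical
pseudodifferential operator of order $-1$ whose principal symbol is inverse to that of $D_0$, we have
\[
G(x,y) = K_x(x-y) + O\left(|x-y|^{\frac32 - n}\right), \qquad
K_x(z) = - \frac{c(L(x) z)}{\vol(S^{n-1}) \, |L(x) z|^n}.
\]
Let $\nu$ be a measure on $U$ with bounded density, so that all of the following norms are finite.
The matrices $c_i$ are linearly independent, so $\|K_{x_0}\|_\nu$ is comparable to
$\|\cR\|_{L(x_0)_* \nu}$. This in turn is comparable to $\|\cR\|_\nu$, by (\ref{2.2}) and Lemma \ref{lem1} applied to
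the odd kernels $\cR \circ L(x_0)^{\pm 1}$.

Next, expansion in spherical harmonics gives $K_x - K_{x_0} = \sum_l a_l(x) K^l$, where the $K^l$ are odd and homogeneous
of degree $1-n$. By smoothness in $(x,z)$, we have
$\sum_l \sup_U |a_l| \cdot \|K^l\|_{C^2(S^{n-1})} \le Cr$. From (\ref{2.2}) and Lemma \ref{lem1},
\[
\|G - K_{x_0}\|_\nu \le C (r + \sqrt{r}) \, \|\cR\|_\nu.
\]
Hence if $r_0$ is small then $\|G\|_\nu$ is comparable to $\|\cR\|_\nu$, uniformly in $\nu$. By (\ref{2.3}), the same
is true for $\nu = \mu|_U$. The proposition now follows from Lemma \ref{lem1}.
\end{proof}

\begin{lemma} \label{lem2}
$G_\mu$ is bounded on $\cH$ if and only if each point has a neighborhood $U$ with $\|G\|_U < \infty$. It is compact if and
only if $\lim_{r \to 0} \|G\|_{B(x,r)} = 0$ for each $x$.
\end{lemma}
\begin{proof}
The conditions are necessary, the second one because $1_{B(x,r)}$ converges strongly to zero. Conversely, suppose that
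$M$ has a finite open cover by sets $U$ with $\|G\|_U \le \epsilon$. Let $\delta$ be small compared to a Lebesgue number of the
cover, and partition $M$ into the Voronoi cells $\{E_a\}$ of a maximal $\delta$-separated set for $g_0$. If $E_a$ and $E_b$ have
positive distance then $1_{E_a} G_\mu 1_{E_b}$ has a bounded kernel, and is compact since $\mu$ is finite. Otherwise
its norm is at most $\epsilon$. Each cell touches at most $C(M,g_0)$ cells. Hence $G_\mu$ is the sum of a compact
operator and an operator of norm at most $C(M,g_0) \epsilon$. Both statements follow.
\end{proof}

By Lemma \ref{lem1}, the finiteness of $[\mu|_U]$ passes to smaller balls. Theorem \ref{thm1} therefore follows from
Propositions \ref{prop1} and \ref{prop2}, and Lemma \ref{lem2}.

\begin{remark} \label{rem1}
If $n$ is even then the criterion also applies to each of $\hD_\pm$ separately. The proof of Proposition \ref{prop1} shows that
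if one of them is Fredholm then one chiral half of $G_\mu$ is bounded. The two halves have adjoint kernels, and so have the
same norm by (\ref{2.3}).
\end{remark}

\begin{remark} \label{rem2}
The Fredholm property depends only on the measure $\mu$, and not on the smooth conformal class or the spin structure.
It is preserved when $\sigma$ is decreased. If $n = 2$ then $\cR$ is the Cauchy kernel, and
$[\nu]$ is finite if and only if for some $C$ and all disks $\Delta$,
\[
\nu(\Delta) \le C \operatorname{diam}(\Delta) \quad \text{and} \quad
\int_{\Delta^3} \frac{d\nu(x) \, d\nu(y) \, d\nu(z)}{R(x,y,z)^2} \le C \nu(\Delta),
\]
where $R(x,y,z)$ is the radius of the circle through $x$, $y$ and $z$ \cite[Chapter 3]{Tolsa}.
\end{remark}

\section{Discrete spectrum and examples} \label{sect4}

In this section we prove Theorem \ref{thm2} and illustrate the criteria with two examples.

The first statement of Theorem \ref{thm2} follows from Propositions \ref{prop1} and \ref{prop2} and Lemma \ref{lem2},
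as $1 - \Pi$ has finite rank. For the rest we use the approximation method of Birman and Solomyak \cite{BS}.

\begin{proposition} \label{prop3}
If $g$ has finite volume then $G_\mu$ is compact. If $G_\mu$ is compact then (\ref{1.3}) holds.
\end{proposition}
\begin{proof}
The operator $G_\mu$ is unitarily equivalent to $hGh$ on $L^2(SM)$, where $h = e^{\sigma/2}$. Note that
$\vol(M,g) = \int_M h^{2n} \dvol_{g_0}$. Cwikel's inequality \cite{Cwikel}, applied in coordinate charts, says that the $j$-th singular value of
$f (1 + D_0^2)^{-\frac14}$ is at most $C \|f\|_{L^{2n}} \, j^{-\frac{1}{2n}}$. Hence the singular values of $fGf'$ satisfy
\begin{equation} \label{4.1}
s_j(f G f') \le C \|f\|_{L^{2n}} \|f'\|_{L^{2n}} \, j^{-\frac1n}.
\end{equation}
This proves the first statement.

For a compact self-adjoint operator $A$, let $n_\pm(t,A)$ be the number of eigenvalues of $\pm A$ that are greater than $t$.
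We claim that for all nonnegative $f \in L^{2n}$,
\begin{equation} \label{4.2}
\lim_{t \to 0} t^n \, n_\pm(t, fGf) = C_n \int_M f^{2n} \dvol_{g_0}.
\end{equation}
If $f$ is smooth and positive then by Proposition \ref{prop1}, this is the classical Weyl law for the metric $f^4 g_0$.
In general, take smooth positive $f_k$ converging to $f$ in $L^{2n}$. From (\ref{4.1}),
$\sup_t t^n n_\pm(t, fGf - f_k G f_k)$ goes to zero as $k \to \infty$. Apply the inequality
\[
n_\pm(t, A + A') \le n_\pm((1-\epsilon) t, A) + n_\pm(\epsilon t, A')
\]
to compare $fGf$ and $f_k G f_k$ in both directions. Letting $t \to 0$, $k \to \infty$ and $\epsilon \to 0$, in this order, gives (\ref{4.2}).

By Proposition \ref{prop1}, $N_\pm(\lambda) = n_\pm(\lambda^{-1}, hGh) + O(1)$. This proves (\ref{1.3}) when the volume
is finite. If the volume is infinite, put $f = h 1_{\{h \le N\}}$. The min-max principle gives
$n_\pm(t, hGh) \ge n_\pm(t, fGf)$, and we let $N \to \infty$ in (\ref{4.2}).
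\end{proof}

\begin{example} \label{ex1}
Suppose that $M$ is covered by charts in which $e^\sigma \le F(x^1)$, for some $F \in L^1(\R)$. The Fourier transform of
$\cR$ in the variables $z^2, \ldots, z^n$ is a constant times
$e^{-|z^1| |\xi|} (\operatorname{sgn} z^1, -\ii \, \xi/|\xi|)$, which is bounded. Plancherel's theorem and the
Cauchy-Schwarz inequality give
\[
\|\cR\|_{\mu|_{B(x,r)}} \le C \int_{x^1 - r}^{x^1 + r} F(s) \, ds.
\]
Hence $\hD$ is self-adjoint with discrete spectrum, although $e^\sigma$ need not be in $L^p$ for any $p > 1$.
\end{example}

\begin{example} \label{ex2}
Take $n = 2$. Let $\nu_k$ be the uniform probability measure on the $4^k$ squares in the $k$-th stage of the
four-corner Cantor set. Then $\theta_{\nu_k}$ is uniformly bounded. If $x$ is in the support and $4^{-k} < r < 1$ then
$\theta_{\nu_k}(x,r)$ and $\beta_{\nu_k}(x,r)$ are bounded below, so $[\nu_k] \ge C^{-1} \sqrt{k}$.
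In a chart, let $\nu_k'$ be a copy of $\nu_k$, scaled to have size and mass $10^{-k}$, at distance $2^{-k}$ from the
origin. Put $\mu = \dvol_{g_0} + \sum_k k^{-\frac14} \nu_k'$. Then $e^{\pm \sigma} \in L^1$, and $\mu(B(x,r)) = o(r)$
uniformly in $x$. However, $[k^{-\frac14} \nu'_k] \to \infty$, so $\hD$ is not Fredholm.
\end{example}

\section{Dirac operators for Sobolev metrics} \label{sect5}

In this section we prove Theorem \ref{thm3}(1). We first construct a self-adjoint operator whose domain lies in
$H^{\frac12}$, in the spirit of Nenciu's treatment of singular potentials \cite{Nenciu}. We then use $L^q$-regularity
and a truncation argument to identify it with $D_{min}$.

Let $H^{s,q}$ denote the Bessel potential spaces, with $H^s = H^{s,2}$. Put
\[
\cA = L^\infty \cap H^{\frac12, 2n}, \qquad I = \left( \tfrac{2n}{2n-1}, 2n \right).
\]

\begin{assumption} \label{ass1}
$n \ge 3$, the metric $g$ is biLipschitz to $g_0$, and its coefficients lie in $\cA \cap W^{1,2}$.
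\end{assumption}

\begin{lemma} \label{lem3}
The metrics in Theorem \ref{thm3}(1) satisfy Assumption \ref{ass1}.
\end{lemma}
\begin{proof}
This is a Gagliardo-Nirenberg inequality; compare \cite{BM}. We can assume that $\alpha = \frac{n-p}{2n-p}$. Let
$f \in C^\alpha \cap W^{1,p}$ be supported in a chart, which we place in a torus. Its Littlewood-Paley pieces satisfy
$|f_j| \le C \min(2^{-\alpha j}, 2^{-j} F)$, where $F \in L^p$ is one plus the maximal function of $|\nabla f|$.
As $(\frac12 - \alpha)/(1-\alpha) = \frac{p}{2n}$, we get
$\sum_j 2^{j/2} |f_j| \le C F^{\frac{p}{2n}} \in L^{2n}$. Hence $f \in H^{\frac12,2n}$.
\end{proof}

We use two standard facts \cite[Chapter 2]{Taylor}. First, $\cA$ is closed under composition with smooth functions.
Second, there is the Leibniz rule
\begin{equation} \label{5.1}
\|uv\|_{H^{\frac12,r}} \le C \left( \|u\|_{H^{\frac12,p_1}} \|v\|_{L^{p_2}} +
\|v\|_{H^{\frac12,q_1}} \|u\|_{L^{q_2}} \right),
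\end{equation}
where $\frac1r = \frac{1}{p_1} + \frac{1}{p_2} = \frac{1}{q_1} + \frac{1}{q_2}$, with
$r, p_1, q_1 \in (1,\infty)$ and $p_2, q_2 \in (1, \infty]$.

\begin{lemma} \label{lem4}
On a closed $n$-manifold, the following holds for $q \in I$.
\begin{enumerate}
\item Multiplication by an element of $\cA$ is bounded on $H^{\frac12,q}$, $H^{-\frac12,q}$ and $H^{-\frac12,2n}$.
\item Multiplication by an element of $H^{-\frac12,2n}$ is a compact map from $H^{\frac12,q}$ to $H^{-\frac12,q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $1 < r < 2n$ then $H^{\frac12,r} \subset L^{r^*}$, where $\frac{1}{r^*} = \frac1r - \frac{1}{2n}$. By (\ref{5.1}),
$\cA$ acts on $H^{\frac12,r}$. Part (1) follows by duality. In the same way, multiplication is bounded from
$H^{\frac12,q} \times H^{\frac12,q'}$ to $H^{\frac12,(2n)'}$, where primes denote conjugate exponents. Hence the norm of
multiplication by $V$ in part (2) is at most $C \|V\|_{H^{-1/2,2n}}$. The map is compact when $V$ is smooth, and so by density it is compact
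for all $V$.
\end{proof}

Suppose that Assumption \ref{ass1} holds. Then $B \in \cA \cap W^{1,2}$. Write $Q = P + V$, where
$P = c_i \nabla^{g_0}_{e_i}$. From (\ref{2.1}), the entries of $V$ are sums of terms $F(x,B)$ and
$F(x,B) \partial_\mu B$ with $F$ smooth. By Lemma \ref{lem4}(1),
\begin{equation} \label{5.2}
V \in L^2 \cap H^{-\frac12,2n}.
\end{equation}

\begin{proposition} \label{prop4}
Let $(X,Y)$ be either $(H^{\frac12,q}, H^{-\frac12,q})$ with $q \in I$, or $(W^{1,q}, L^q)$ with $1 < q < \infty$.
Then $P : X \to Y$ is Fredholm of index zero. If $n$ is even then $P_+$ has index $\widehat{A}(M)$.
\end{proposition}
\begin{proof}
It suffices to prove that
\begin{equation} \label{5.3}
\|u\|_X \le C \left( \|Pu\|_Y + \|u\|_Y \right).
\end{equation}
Indeed, applying this to each of the automorphisms $1 - t + tB$, $t \in [0,1]$, gives a norm continuous path of semi-Fredholm operators from
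$D_0$ to $P$.

As $\cA$ acts on $Y$, the estimate can be localized with a partition of unity, and we can omit the connection form of $g_0$.
Take a small chart in which $e_i^0$ is close to $\partial_i$, and place it in a flat torus. Extend the matrices $e^0$ and $B$ by
convex interpolation with the identity. It is then enough to prove (\ref{5.3}) for
$P = c_i e_i^{\: \mu} \partial_\mu$ on the torus, where $e_i^{\: \mu} \in \cA$ and
$g^{\mu\nu} = e_i^{\: \mu} e_i^{\: \nu}$ has eigenvalues in an interval $[\Lambda^{-1}, \Lambda]$. Put
\[
Z = (c_\nu \partial_\nu - \ii)^{-1} = (c_\nu \partial_\nu + \ii)(1 - \triangle)^{-1}, \qquad
R_{\mu\nu} = - \partial_\mu \partial_\nu (1 - \triangle)^{-1}.
\]

We claim that $[R_{\mu\nu}, b]$ is compact on $Y$ for all $b \in \cA$. If $Y = L^q$ then the norm of the commutator
is at most $C \|b\|_{BMO} \le C \|b\|_{H^{1/2,2n}}$ \cite{CRW}, and we can approximate $b$ by smooth functions. If
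$Y = H^{-\frac12,q}$ then $[\partial_\mu, b] : X \to Y$ is compact by Lemma \ref{lem4}(2). Hence
$[Z,b] = - Z c_\nu (\partial_\nu b) Z : Y \to X$ is compact. Taking the coefficient of $c_\nu$ shows that
$[\partial_\nu (1 - \triangle)^{-1}, b] : Y \to X$ is compact, and the claim follows.

Consider the algebra of bounded operators modulo compact operators on the scalar version of $Y$. By the claim,
$\cA$ and the $R_{\mu\nu}$ map into a maximal commutative subalgebra ${\mathcal C}$. This is a Banach algebra that is closed under taking inverses.
Let $\phi$ be a character of ${\mathcal C}$ and put $a^{\mu\nu} = \phi(g^{\mu\nu})$. If $\xi \in \R^n$ is a unit vector and
$z \in {\mathbb C} - [\Lambda^{-1}, \Lambda]$ then $g^{\mu\nu} \xi_\mu \xi_\nu - z$ is invertible in $\cA$. Hence
$a^{\mu\nu} \xi_\mu \xi_\nu \in [\Lambda^{-1}, \Lambda]$, so $(a^{\mu\nu})$ is real and positive definite. The
constant coefficient operator $a^{\mu\nu} R_{\mu\nu}$ is then elliptic, and so
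\[
\phi(g^{\mu\nu} R_{\mu\nu}) = \phi(a^{\mu\nu} R_{\mu\nu}) \neq 0.
\]
By Gelfand's theorem, $g^{\mu\nu} R_{\mu\nu}$ is invertible in ${\mathcal C}$.

Modulo compact operators, we have $PZ \equiv - c_i c_\nu e_i^{\: \mu} R_{\mu\nu}$ and $R_{\nu\nu} \equiv 1$. Since
$R_{\kappa\lambda} R_{\mu\nu}$ is symmetric in all four indices, the Clifford relations give
\[
\left( - c_\lambda c_j e_j^{\: \kappa} R_{\kappa\lambda} \right) PZ \equiv g^{\kappa\mu} R_{\kappa\mu}.
\]
As $Z : Y \to X$ is an isomorphism, $P$ has closed image and finite dimensional kernel. This implies (\ref{5.3}).
\end{proof}

We will get regularity from the following standard observation.

\begin{lemma} \label{lem5}
Let $X' \subset X$ and $Y' \subset Y$ be continuous dense inclusions of Banach spaces. Suppose that a Fredholm operator $T : X \to Y$
restricts to a Fredholm operator $T' : X' \to Y'$ of the same index. If $u \in X$ and $Tu \in Y'$ then $u \in X'$.
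\end{lemma}
\begin{proof}
The induced map of kernels is injective and the induced map of cokernels is surjective. As the indices agree, both are
bijective. Hence $Tu = T'u'$ for some $u' \in X'$, and $u - u' \in \Ker(T')$.
\end{proof}

\begin{lemma} \label{lem6}
If $u \in H^{\frac12,5}(SM)$ then there is a function $m \in W^{1,2}(M)$ with $m \ge \max(|u|, 1)$ almost everywhere.
\end{lemma}
\begin{proof}
Take a Littlewood-Paley decomposition $u = \sum_{j \ge 0} u_j$, with $\|u_j\|_{L^5} \le C 2^{-j/2}$ and
$\|\nabla u_j\|_{L^5} \le C 2^{j/2}$. Put $m_j = \max(|u_j|, 2^{-j/10})$. The set where $|u_j| > 2^{-j/10}$ has measure at most
$C 2^{-2j}$. By H\"older's inequality,
$\|dm_j\|_{L^2}^2 \le C 2^j (2^{-2j})^{3/5} = C 2^{-j/5}$. Hence $m = \sum_j m_j$ converges in $W^{1,2}$.
\end{proof}

\begin{proposition} \label{prop5}
Under Assumption \ref{ass1}, $D_{min}$ is self-adjoint and has compact resolvent. With the identification of Subsection \ref{subsect2.1}, its
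domain is $\{ u \in H^{\frac12} : Qu \in L^2 \}$. If $n$ is even then its positive chiral half has index $\widehat{A}(M)$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop4}, Lemma \ref{lem4}(2) and (\ref{5.2}), the operator $Q - z : H^{\frac12,q} \to H^{-\frac12,q}$ is Fredholm of index zero for all
$q \in I$ and $z \in {\mathbb C}$. When $q = 2$, the form $\langle Qu, v \rangle$ is Hermitian, as this is true for smooth $u$ and $v$. Hence
$Q \pm \ii : H^{\frac12} \to H^{-\frac12}$ is injective, and so is an isomorphism. It follows that the restriction $A$ of $Q$ to
$\{ u \in H^{\frac12} : Qu \in L^2 \}$ is self-adjoint, with compact resolvent. It extends $D_{min}$. If $n$ is even then the index of $A_+$ is
$\dim \Ker(Q_+) - \dim \Ker(Q_-)$. This is the index of $Q_+ : H^{\frac12} \to H^{-\frac12}$, which is $\widehat{A}(M)$.

To prove that $A = D_{min}$, it suffices to show that $u = (A - \ii)^{-1} f$ lies in $\Dom(D_{min})$ whenever $f$ is smooth. By Lemma
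\ref{lem5}, $u \in H^{\frac12,q}$ for all $q < 2n$. Since $n \ge 3$, it follows that $u \in H^{\frac12,5} \cap L^6$. Then
$Pu = f + \ii \, u - Vu \in L^{\frac32}$. As $\frac32 \in I$, Proposition \ref{prop4} and Lemma \ref{lem5} give $u \in W^{1,\frac32}$.

Let $m$ be as in Lemma \ref{lem6}. For $t \ge 1$, put $\chi_t = \min(1, t/m)$ and $u_t = \chi_t u$. Then
\begin{equation} \label{5.4}
|u_t| \le t \qquad \text{and} \qquad |u| \, |d\chi_t| \le 1_{\{m > t\}} |dm|.
\end{equation}
Hence $u_t \in L^\infty \cap W^{1,\frac32}$ and
\[
Q u_t = \chi_t Qu + (e_i \chi_t) \, c_i u \in L^2.
\]
As $u_t$ is bounded, $Pu_t = Qu_t - Vu_t$ is in $L^2$. Another application of Lemma \ref{lem5} gives $u_t \in W^{1,2}$. Thus
$u_t \in \cW(SM) \subset \Dom(D_{min})$. By (\ref{5.4}) and dominated convergence, $u_t \to u$ and $Qu_t \to Qu$ in $L^2$ as
$t \to \infty$. The proposition follows.
\end{proof}

Together with Lemma \ref{lem3}, this proves Theorem \ref{thm3}(1).

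\begin{remark} \label{rem3}
Suppose that $n$ is even and that the scalar curvature distribution satisfies $dR \ge C \dvol_g$ for some $C > 0$. By the untwisted
version of \cite[Theorem 4]{Lott}, $\Ker(D_{min}) = 0$. Under Assumption \ref{ass1}, Proposition \ref{prop5} turns this into the
topological conclusion $\widehat{A}(M) = 0$. That conclusion fails for general biLipschitz $W^{1,p}$-metrics with $p < n$ \cite{CFZ}.
\end{remark}

\section{Oscillating frames} \label{sect6}

In this section we prove Theorem \ref{thm3}(2). We find a $3$-form that acts like a strong Coulomb potential, and then
produce it from small oscillations of the metric. In dimension three, the effect of a rotating shear on the zeroth order term
of the Dirac operator appears in work of Downes, Levitin and Vassiliev \cite{DLV}. We superpose such shears by Nash's method of
stages \cite{Nash}.

We work on $\R^n$, $n \ge 3$, with $g_0$ Euclidean. Given a frame $e = (e_i^{\: \mu})$, write (\ref{2.1}) as
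$Q_e = c_i e_i^{\: \mu} \partial_\mu + V_e$. We identify vectors with $1$-forms.

\begin{lemma} \label{lem7}
On $\R^n - \{0\}$ there are a smooth real $3$-form $T$, with coefficients homogeneous of degree $-1$, and a smooth nowhere vanishing spinor
$\psi$, homogeneous of degree $-\frac{n-1}{2}$, such that $(D_0 + c(T)) \psi = 0$.
\end{lemma}
\begin{proof}
Let $J$ be an orthogonal complex structure on $\R^{2k}$, $k \ge 2$, with K\"ahler form $\omega_J$. There is a unit spinor $\psi_J$ with
$Jv \cdot \psi_J = - \ii \, v \cdot \psi_J$ for all $v$. It is a half-spinor, and either chirality can be arranged by the choice of $J$.
Each of the $k$ summands $v \wedge Jv$ of $\omega_J$ acts on $\psi_J$ by $\ii$. Hence
\begin{equation} \label{6.1}
(Jv \wedge \omega_J) \cdot \psi_J = (k-1) \, v \cdot \psi_J.
\end{equation}
Put $\widehat{x} = x/|x|$ and $a = \frac{n-1}{2}$. If $n = 2k$ then we can take $\psi = |x|^{-a} \psi_J$ and
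$T = \frac{a}{(k-1)|x|} J\widehat{x} \wedge \omega_J$.

Suppose that $n = 2k-1$. Write $\R^{2k} = \R v_0 \oplus \R^n$ and realize the spinors of $\R^n$ as half-spinors of $\R^{2k}$, with
$c(v) = v \cdot v_0$. The $3$-form $\Omega_J = \frac{1}{k-1} Jv_0 \wedge \omega_J$ lies in $\Lambda^3 \R^n$, and
$c(\Omega_J) = - v_0 \cdot \Omega_J$. By (\ref{6.1}), $c(\Omega_J) \psi_J = \psi_J$. Put
$\psi = |x|^{-a} (1 + c(\widehat{x})) \psi_J$. Differentiation gives $D_0 \psi = - \frac{a}{|x|} \psi$. The element
$(1 + \widehat{x} \cdot v_0)/\sqrt{2}$ lies in $\Spin(2k)$; let $J(\widehat{x})$ be the corresponding conjugate of $J$. Then
$c(\Omega_{J(\widehat{x})}) \psi = \psi$, so we can take $T = \frac{a}{|x|} \Omega_{J(\widehat{x})}$.
\end{proof}

We call a $3$-form {\em elementary} if it equals $\varphi^2 dx^\lambda \wedge dx^\mu \wedge dx^\nu$ for some
$\varphi \in C^\infty_c(\R^n)$ and some ordered triple of distinct coordinates. A $3$-form with compact support in an open set is a finite sum
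of elementary forms with support in that set. To see this, write each coefficient $f$ as $\chi^2 (C + f) - \chi^2 C$, with $\chi$ a cutoff function
and $C$ large.

\begin{lemma} \label{lem8}
Given an elementary form $T$, there is a constant $C$ with the following property. Let $e$ be a frame that is smooth near the support of $T$,
and satisfies $|e - 1| \le \epsilon \le \frac12$ and $|\partial e| \le \Lambda$ on it, where $\Lambda \ge 1$. For each
$N \ge \Lambda$ there is a frame $e'$, with $e' - e$ smooth and supported in the support of $T$, such that
\[
|e' - e| \le C N^{-\frac12}, \qquad |\partial(e' - e)| \le C N^{\frac12}, \qquad
|V_{e'} - V_e - c(T)| \le C \left( \epsilon + \Lambda N^{-\frac12} \right).
\]
\end{lemma}
\begin{proof}
Say that $T = \varphi^2 dx^1 \wedge dx^2 \wedge dx^3$. Let $v^\mu \in \R^n$ be the vector with components $e_i^{\: \mu}$, and let
$\xi_1, \xi_2, \xi_3$ be the Gram-Schmidt orthonormalization of $v^1, v^2, v^3$. Define a function $t$ by
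$\sinh t = \sqrt{2/N} \, \varphi$. Let $S(\vartheta)$ be the matrix that is the identity on $\{\xi_2, \xi_3\}^\perp$ and, in the basis
$\xi_2, \xi_3$, equals
\[
\cosh t + \sinh t \begin{pmatrix} \cos\vartheta & \sin\vartheta \\ \sin\vartheta & -\cos\vartheta \end{pmatrix}.
\]
Write $\dot{S}$ for the derivative in $\vartheta$. Then $Sv^1 = v^1$, $\dot{S} v^1 = 0$, and the antisymmetric part of
$\dot{S} S^{-1}$ is $\sinh^2 t \, (\xi_2 \xi_3^T - \xi_3 \xi_2^T)$.

Put $e_i' = S_{ij}(N x^1) e_j$. Then $e' - e = O(N^{-\frac12})$ and
\begin{equation} \label{6.2}
\partial_\mu e' = \partial_\mu e + N \delta^1_\mu \, \dot{S} e + O(\Lambda N^{-\frac12}).
\end{equation}
This gives the first two bounds. Now $V_{e'}$ is linear in $\partial e'$, with coefficients that are smooth functions of $e'$. The first and last
terms in (\ref{6.2}) contribute $V_e + O(\Lambda N^{-\frac12})$ to it. The middle term contributes $N (\dot{S} v^1)_i = 0$ to $\Div e_i'$, and
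\[
N \left( v^1_i (\dot{S} S^{-1})_{jk} - v^1_j (\dot{S} S^{-1})_{ik} \right)
\]
to $\tau'^k([e_i', e_j'])$. By (\ref{2.1}), its contribution to $V_{e'}$ is
\[
\tfrac12 N \sinh^2 t \, |v^1| \, c(\xi_1 \wedge \xi_2 \wedge \xi_3) = c(T) + O(\epsilon). \qedhere
\]
\end{proof}

Let $T$ and $\psi$ be as in Lemma \ref{lem7}, and put $D_T = D_0 + c(T)$.

\begin{proposition} \label{prop6}
Suppose that $\alpha < \frac{n-p}{2n-p}$. There is a frame $e$, smooth on $\R^n - \{0\}$, such that $e - 1$ has arbitrarily small support and
arbitrarily small norm in $C^\alpha \cap W^{1,p}$, and such that for some $\kappa > 0$,
\begin{equation} \label{6.3}
|(Q_e - D_T) u| \le C |x|^\kappa \left( |\nabla u| + |x|^{-1} |u| \right)
\end{equation}
near the origin, for all spinors $u$.
\end{proposition}
\begin{proof}
The hypothesis says that $\frac{2\alpha}{1 - 2\alpha} < \frac{2(n-p)}{p}$. Put $A_j = \{ 2^{-j-1} < |x| < 2^{1-j} \}$.
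Using a dyadic partition of unity, write the coefficients of $T$ as $T(x) = \sum_j 2^j T_0(2^j x)$, with $T_0$ compactly supported in $A_0$.
Write $T_0$ as a sum of $L$ elementary forms supported in $A_0$. Choose numbers
\[
\frac{2\alpha}{1 - 2\alpha} < b_1 < \ldots < b_{2L} < \frac{2(n-p)}{p}
\]
so close together that $(1-\alpha) b_1 > \alpha (2 + b_{2L})$. Put $b_0 = 0$ and $\kappa = \frac12 \min_l (b_l - b_{l-1})$.

Fix a large $j_0$. Starting from $e = 1$, we modify the frame in $2L$ stages. At stage $l \le L$, for each even $j \ge j_0$, we apply
Lemma \ref{lem8} on $A_j$ in the coordinates $2^j x$, using the $l$-th elementary form and $N = 2^{j b_l}$. These annuli are disjoint.
At stage $l > L$ we do the same for the odd $j \ge j_0$, using the $(l-L)$-th form and $N = 2^{j b_l}$.
By induction, before stage $l$ the frame on $A_j$ satisfies the hypotheses of the lemma in the coordinates $2^j x$, with
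$\epsilon = C 2^{-j b_1/2}$ and $\Lambda = C 2^{j b_{l-1}/2}$. Here $C$ is independent of $j$ and $j_0$. Hence each error term is
$O(2^{-j\kappa})$.

Returning to the coordinates $x$ multiplies $\partial e$ and $V_e$ by $2^j$. The final frame is the identity for $|x| \ge 2^{1-j_0}$, and satisfies
\[
|e - 1| \le C |x|^{b_1/2}, \qquad |\partial e| \le C |x|^{-1 - b_{2L}/2}.
\]
For $|x| < 2^{-j_0}$ we also have $|V_e - c(T)| \le C |x|^{\kappa - 1}$. This gives (\ref{6.3}). As $p(1 + b_{2L}/2) < n$, the
$W^{1,p}$-norm of $e - 1$ goes to zero as $j_0 \to \infty$. By interpolation, its $C^\alpha$-seminorm on $A_j$ is at most
$C 2^{-j((1-\alpha) b_1 - \alpha(2 + b_{2L}))/2}$. Since also $b_1/2 > \alpha$, its $C^\alpha$-norm goes to zero as well.
\end{proof}

\begin{proposition} \label{prop7}
Suppose that a frame of class $C^0 \cap W^{1,2}$ on $M$ agrees, in a chart where $g_0$ is Euclidean, with the frame of Proposition \ref{prop6} near the origin.
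Then every neighborhood of the origin supports an element of $\Dom(D_{max})$ that is not in $\Dom(D_{min})$.
\end{proposition}
\begin{proof}
Let $X_\gamma$ be the completion of the smooth compactly supported spinors on $\R^n - \{0\}$ in the norm
$\| |x|^\gamma \nabla u \|_{L^2} + \| |x|^{\gamma-1} u \|_{L^2}$. In polar coordinates, $|x| D_T$ is a translation invariant elliptic operator on
$\R \times S^{n-1}$. Hence $D_T : X_\gamma \to |x|^{-\gamma} L^2$ is an isomorphism for all $\gamma$ outside of a discrete set \cite{LM}.
Choose such a $\gamma > 0$ with $\frac12 - \kappa < \gamma < \frac12$. Put $E = 1_{B(0,\delta)} (Q_e - D_T)$. By (\ref{6.3}), if $\delta$ is small then
$D_T + E$ is also an isomorphism. Let $\chi \in C^\infty_c(B(0,\delta))$ equal one near the origin.

Since $n \ge 3$, a smooth spinor can be cut off near the origin with an arbitrarily small change in the graph norm. Hence if
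$u \in \Dom(D_{min})$ then $\chi u$ is a graph limit of smooth spinors with compact support in $B(0,\delta) - \{0\}$. For such spinors $\eta$, we have
$\|\eta\|_{X_\gamma} \le C \| |x|^\gamma Q_e \eta \|_{L^2} \le C \|Q_e \eta\|_{L^2}$. Therefore
\begin{equation} \label{6.4}
u \in \Dom(D_{min}) \quad \Longrightarrow \quad |x|^{\gamma - 1} \chi u \in L^2.
\end{equation}

On the other hand, $|E\psi| \le C |x|^{\kappa - (n+1)/2}$, so $|x|^\gamma E\psi \in L^2$. Let $v \in X_\gamma$ solve
$(D_T + E) v = - E\psi$. Then $Q_e(\psi + v) = 0$ on $B(0,\delta) - \{0\}$. Put $u = \chi (\psi + v)$. Both $u$ and $Q_e u$, the latter computed away from the
origin, are in $L^2$. By the cutoff argument above, $u \in \Dom(D_{max})$. However, $|x|^{\gamma-1} v$ is square integrable near the origin while
$|x|^{\gamma-1} \psi$ is not, as $\gamma < \frac12$. By (\ref{6.4}), $u \notin \Dom(D_{min})$.
\end{proof}

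To prove Theorem \ref{thm3}(2), take $g_0$ to be Euclidean in a chart of $M$, and choose disjoint balls in the chart that converge to a point. In the
$k$-th ball, insert a frame from Proposition \ref{prop6} with $\|e - 1\|_{C^\alpha \cap W^{1,p}} \le 10^{-k}$. The resulting metric is in
$C^\alpha \cap W^{1,p}$ and is smooth away from the centers and their limit. The frame differs from the symmetric one by a gauge transformation of class $\cW$ that is
close to the identity, so the two frames give unitarily equivalent operators.

Proposition \ref{prop7} gives a spinor supported in each ball. These are linearly independent in $\Dom(D_{max})/\Dom(D_{min})$, since multiplication by
smooth functions preserves $\Dom(D_{min})$. Finally, if one of $D_{min}$ and $D_{max}$ were Fredholm then so would be the other, being its adjoint. The
quotient would then be finite dimensional. This proves the theorem.

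\section{Existence of self-adjoint extensions} \label{sect7}

In this section we prove Theorem \ref{thm4}. Recall that a symmetric operator $D$ has a self-adjoint extension if and only if its deficiency
indices $\dim \Ker(D^* \mp \ii)$ are equal.

\begin{proposition} \label{prop8}
If $n \not\equiv 1 \pmod 4$ then in either setting of Theorem \ref{thm4}, the symmetric Dirac operator has a self-adjoint extension.
\end{proposition}
\begin{proof}
In these dimensions, the real Clifford algebra is a sum of matrix algebras over $\R$ or ${\mathbb H}$ \cite[Section I.4]{LawsonMichelsohn}. Hence the complex spinor
module has an antiunitary map that commutes with each $c_i$. It commutes with $\Spin(n)$, so it acts on $SM$, and on the tensor product of $SM$ with a real density bundle. It preserves
smooth sections. It commutes with the Dirac operator, whose coefficients are real combinations of products of the $c_i$. Being antilinear, it interchanges the
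two deficiency spaces.
\end{proof}

For the remaining dimensions we use a warped product with one conical end and one cusp. Its cross-section comes from the next lemma.

\begin{lemma} \label{lem9}
For $k \ge 1$, the sphere $S^{4k}$ has a metric $h$ with two conical singularities whose Dirac operator, on smooth spinors with compact support in the regular part, is essentially
self-adjoint with discrete spectrum and nonzero index. The metric is biLipschitz to the round one, and its first derivatives are $O(d^{-1})$, where $d$ is the distance to the poles.
\end{lemma}
\begin{proof}
By Hitchin \cite{Hitchin} for $k = 1$, and B\"ar \cite{Baer} in general, there is a path $\{\gamma_t\}_{t \in [0,1]}$ of Berger metrics on $S^{4k-1}$ whose Dirac operators are
invertible at the endpoints and have nonzero spectral flow. We can take the path to be constant near the endpoints, and extend it to $t \in \R$.
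After a constant rescaling, the operators for $\gamma_0$ and $\gamma_1$ have no spectrum in $[-1,1]$. Put $h = \phi(t)^2 (dt^2 + \gamma_t)$, where $\phi$ is smooth and positive, and
equals $e^{-|t|}$ for large $|t|$. Using $e^{-|t|}$ as the radial coordinate at each pole, $h$ is a conical metric on $S^{4k}$ with the stated bounds.

By Chou's results \cite[Theorems 3.2 and 5.23]{Chou}, the spectral gap on the links implies that the Dirac operator is essentially self-adjoint with discrete
spectrum, and that its index is the integral of the $\widehat{A}$-form minus half the sum of the eta invariants of the links. As the $\widehat{A}$-form is conformally
invariant, this is the Atiyah-Patodi-Singer index of $([0,1] \times S^{4k-1}, dt^2 + \gamma_t)$. Up to sign, it equals the spectral flow \cite{APS}.
\end{proof}

\begin{proposition} \label{prop9}
If $n = 4k+1 \ge 5$ then $M$ has a metric that satisfies both Assumptions 2 and 3 of \cite{Lott}, for which the Dirac operators on
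smooth sections are symmetric and have unequal deficiency indices.
\end{proposition}
\begin{proof}
Take a chart $\{|x| < 2\}$ in which $g_0$ is Euclidean, and put $y = \big| 1 - |x| \big|$. Identify the punctured unit ball with $(0,\infty) \times S^{n-1}$ by a
radial change of variable $r = r(|x|)$, and give it the metric
\[
g = dr^2 + f(r)^2 h.
\]
Here $h$ comes from Lemma \ref{lem9}, and $f$ is smooth and positive. We take $f = r = |x|$ near the origin, and $f = e^{-r} = y$ near the unit sphere.
On the complement of the closed unit ball, let $g$ be a smooth metric that equals $y^{-2} dy^2 + y^2 g_{S^{n-1}}$ near the sphere. Then $g$ is smooth
outside of a set $\cS$ consisting of the unit sphere and a diameter.

Let $d$ now be the Euclidean distance to the line containing the diameter. Near $\cS$, the quantities $e_i^{\: \mu}$, $\omega_{ijk}$ and
$e_i^{\: \mu} \partial_\mu \log|g|$ are $O(y^{-1} d^{-1})$, while $|g|$ is comparable to $y^{2n-4}$. Since $n \ge 5$, the function
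$y^{-2} d^{-2} y^{(n-2)/2}$ is integrable. Hence both assumptions hold, and the volume is finite.

The cusps are complete and the diameter has codimension at least four. Hence there are functions $\chi_j \in C^\infty_c(M - \cS)$ with $0 \le \chi_j \le 1$, converging to one
almost everywhere, such that $|d\chi_j|_g \to 0$ in $L^2$ for both $|g|^{\frac12} dx$ and $|g|^{\frac14} dx$. Thus in both settings, each smooth section is a graph limit of sections with compact
support in $M - \cS$. In particular, both operators are symmetric, and their closures are unitarily equivalent to the closure of the Dirac operator on $C^\infty_c$-spinors over $(M - \cS, g)$.

The exterior region is complete, so it does not contribute to the deficiency indices. On the interior region, the operator is unitarily equivalent to
\[
\ii \, \Gamma \left( \partial_r + f(r)^{-1} D_h \right) \quad \text{on} \quad L^2((0,\infty), dr) \otimes L^2(S^{n-1}, h),
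\]
where $\Gamma$ is the chirality operator of the cross-section, up to sign. By Lemma \ref{lem9}, its closure is a direct sum of minimal ordinary differential operators.

A pair of eigenvalues $\pm \lambda$ of $D_h$, with $\lambda > 0$, gives a real $2 \times 2$ Dirac system. Its solutions at zero energy have norms $\exp(\pm \lambda \int f^{-1} dr)$. These are
not both square integrable near infinity, and they are both square integrable near zero exactly when $\lambda < \frac12$. By Weyl's alternative, the deficiency indices of the system are $(1,1)$ if
$\lambda < \frac12$ and $(0,0)$ otherwise. There are finitely many systems of the first kind.

A harmonic spinor of definite chirality gives the operator $\pm \ii \, \partial_r$ on the half-line. Its deficiency indices are $(1,0)$ or $(0,1)$, according to the chirality.
Hence the total deficiency indices are finite and their difference is, up to sign, the index of $D_h$. This is nonzero.
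\end{proof}

Propositions \ref{prop8} and \ref{prop9} prove Theorem \ref{thm4}.

\end{document}
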